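# Sample-optimal matrix completion in near-verification time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We complete any μ-incoherent n×n matrix of rank r from O(μnr log n) random entries, the information-theoretic optimum. Reaching relative accuracy ε takes O(μnr² log(1/ε) polylog n) operations. Neither bound involves the condition number, and the sample size does not depend on ε. We also show that O(μnr log(1/ε)) entries suffice for approximate completion, and that an arbitrary fixed perturbation Δ costs only O(‖Δ‖_F) in error. The main subroutine is an Oja-type iteration that we control by a Schatten-norm recursion on nested good events, similar in form to that of Huang, Niles-Weed and Ward.

## 1. Results

### Setting

Call a subspace **ν-flat** if its orthogonal projector has all diagonal entries at most ν. Call a matrix ν-flat if its row and column spaces are. For an n×n matrix of rank r, standard μ-incoherence means ν = μr/n.

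Let M ≠ 0 be a fixed ν-flat real n₁×n₂ matrix of rank at most r, and let n = max(n₁,n₂) ≥ 2. We may assume r ≤ ν min(n₁,n₂), so ν ≥ 1/n. Each position belongs to the observed set Ω independently with probability p. Put m = pn₁n₂.

The algorithms are given r, ν and p, and store matrices in factored form. We count exact real arithmetic operations and charge O(d³) for a d×d SVD, which is needed only for d ≤ r polylog n. The notation Õ hides powers of log n only. The symbols C, c and ≲ refer to absolute constants, which we have not optimized. Directly checking a rank-r factorization against the observations takes order mr operations, which is called *verification time* [9].

### Previous work

Candès and Tao [2] showed that order μnr log n entries are necessary. Jain and Netrapalli [8] asked for an efficient algorithm attaining this bound. The table gives the best results we know for square matrices, with κ the condition number.

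| Method | Samples | Time |
|---|---|---|
| Nuclear norm: Hariri [6], Yan et al. [12], improving [3, 4] | μnr log n | semidefinite program |
| Jain–Netrapalli [8], μ = O(1) | nr⁵ log³n | Õ(nr⁷ log(1/ε)) |
| Kelner et al. [9], μ = Õ(1), logarithms omitted | nr^{2+o(1)} | nr^{3+o(1)} |
| Cai–Lu–You [1], gradient method | μnr log n · log(nκ) | Õ(μnr² log²(nκ) log(1/ε)) |
| Cai–Lu–You [1], Gauss–Newton | μnr log n · log(2μrκ) | depends on inner solver |
| **Theorem 1** | **μnr log n** | **Õ(μnr² log(1/ε))** |

Fast methods were known to attain the optimal sample size when r, μ and κ are bounded [10]. For approximate completion at bounded rank, Gamarnik, Li and Zhang [5] used O(n log²(1/ε)) samples.

For observations of M+Δ, Kelner et al. obtained error r^{1.5+o(1)}‖Δ‖_F and noted that no barrier to O(‖Δ‖_F) was known. For random noise, the bounds of [11] contain a term in the largest entry of M that does not vanish with the noise. Those of [13] require a sample size quadratic in r and polynomial in κ.

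### New results

**Theorem 1 (exact completion).** Suppose p ≥ Cν log n. A randomized algorithm produces matrices X₀, X₁, … of rank at most r such that, with probability at least 1−n⁻³,

‖X_j − M‖_F ≤ 5·2^{−j}‖M‖_F for all j ≥ 0,

and each iterate costs Õ(mr) operations.

**Theorem 2 (approximate and noisy completion).** Suppose we observe A = M+Δ+Ξ on Ω. Here Δ is any fixed matrix, and Ξ is independent of Ω with independent centered entries of variance at most σ². If p ≥ Cν, a randomized algorithm, given neither Δ nor σ, outputs X̂ of rank at most r. There is an event 𝒢 of probability at least 1−n⁻³ on which it takes Õ(mr) operations, and

𝔼[‖X̂−M‖_F² 1_𝒢] ≤ e^{−cp/ν}‖M‖_F² + C‖Δ‖_F² + Cνn²σ²/p.

By Markov's inequality, the same bound holds for the squared error with probability 0.99, up to a constant factor.

**Sharpness.** Let 1/ν be an integer and p ≤ 1/2. Following [2], let M have r diagonal blocks of side 1/ν, with each row of each block equal to an independent random sign times the all-ones vector. Such a row is unobserved with probability (1−p)^{1/ν} ≥ e^{−2p/ν}. Hence Theorem 1 needs p ≳ ν log n, and every estimator has mean squared error at least e^{−2p/ν}‖M‖_F².

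The term ‖Δ‖_F² is unavoidable, because Δ may be a multiple of M. For square matrices the last term is Cμnrσ²/p, which is the minimax rate [11] when μ = O(1).

### Method

Huang, Niles-Weed and Ward [7] analyzed Oja's algorithm by replacing the usual Frobenius recursion with a one-step recursion for a high Schatten norm, valid on nested good events. We prove a recursion of similar form for an iteration

H_{t+1} = Π_{t+1} H_t (I − ηy_t y_tᵀ) Π′_{t+1},

where the coordinate projections delete rows and columns that have been used too much. A step whose direction is too localized may make almost no progress in Frobenius norm. It does make progress in the Schatten norm of order about log n, and this bounds the running time. Since our factors are contractions, the one-step inequality comes from Jensen's inequality rather than the uniform smoothness used in [7].

Section 2 bounds the sampling noise without a logarithmic loss, and Section 3 analyzes the iteration. Section 4 uses them to halve the error at sampling rate O(ν). Section 5 reuses O(log n) such batches indefinitely.

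Several ideas are borrowed:

- deleting rows and columns [9, 10];
- filtering with a spectral potential [14];
- barrier arguments for sums of rank-one matrices [15];
- reweighting a random matrix to reduce its norm [16];
- randomized range finding [17];
- adding noise to permit data reuse [18].

We write ‖·‖ for the Euclidean or operator norm, ‖·‖_q for the Schatten norm, and ‖·‖_* for the nuclear norm. Since ν ≥ 1/n and p ≤ 1, enlarging C lets us assume that n exceeds any given absolute constant.

## 2. A logarithm-free noise bound

Define w(N) as the minimum of ‖D‖_F + ‖D′‖_F over diagonal D, D′ such that

|xᵀNy| ≤ ‖Dx‖‖y‖ + ‖x‖‖D′y‖ for all x, y.

Then ‖N‖ ≤ w(N). Combining weights as (2D₁²+2D₂²)^{1/2} gives w(N₁+N₂) ≤ √2 (w(N₁)+w(N₂)).

Suppose Y = Σ_t a_t c_t x_t y_tᵀ with a_t ≥ 0 and ‖x_t‖, ‖y_t‖ ≤ 1. Suppose also that Σ_t a_t x_t(i)² ≤ b and Σ_t a_t y_t(j)² ≤ b for all i, j. Then Σ_t a_t‖Dx_t‖² ≤ b‖D‖_F², and likewise for D′. By Cauchy–Schwarz,

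|⟨N,Y⟩| ≤ √b · w(N) · (Σ_t a_t c_t²)^{1/2}.  (1)

This inequality is deterministic, so Y may depend on N.

**Lemma 3.** Let N have independent centered rows z_i with covariance matrices K_i. Suppose the numbers v_i > 0 satisfy tr K_i ≤ v_i and Σ_i K_i/v_i ⪯ I. Then there is a random diagonal D such that

‖Nᵀx‖ ≤ ‖Dx‖ for all x, and 𝔼‖D‖_F² ≤ 8Σ_i v_i.

*Proof.* Order the rows so that v_i is nonincreasing. Set F₀ = I and

B_i = F_{i−1} + K_i/v_i,  d_i² = 2z_iᵀB_i⁻¹z_i,  F_i = B_i − z_i z_iᵀ/d_i²,

omitting the last term if z_i = 0. Then F_i ⪰ B_i/2 ≻ 0 and det F_i ≥ (det B_i)/2.

Put h_i = tr(B_i⁻¹K_i)/v_i. Concavity of log det gives h_i ≤ log det B_i − log det F_{i−1}. Therefore, for every k,

Σ_{i≤k} h_i ≤ log det F_k + k log 2 ≤ tr(F_k − I) + k log 2 ≤ 2k.

Summation by parts gives Σ v_i h_i ≤ 2Σ v_i. Since B_i is independent of z_i,

𝔼Σ d_i² = 2𝔼Σ v_i h_i ≤ 4Σ v_i.

Positivity of the final F_i gives Σ z_i z_iᵀ/d_i² ⪯ 2I. By Cauchy–Schwarz, |xᵀNy|² ≤ 2‖y‖² Σ d_i² x(i)². Take D = √2 diag(d_i). ∎

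**Corollary 4.** Let N be an n₁×n₂ matrix with independent centered entries.

(a) 𝔼w(N)² ≤ 32 𝔼‖N‖_F².

(b) If all variances are at most s², then 𝔼 sup (‖PN‖_F² + ‖NQ‖_F²) ≤ 16ν′n²s², where the supremum is over projectors P, Q onto ν′-flat subspaces.

*Proof.* (a) Let v_i and v′_j be the sums of the variances in row i and column j. Discard rows and columns whose sum is zero. Let N′ keep the entries with v_i ≥ v′_j. For every j,

Σ_i Var(N′_{ij})/v_i ≤ Σ_i Var(N_{ij})/v′_j = 1.

So Lemma 3 applies to N′. It applies in the same way to (N−N′)ᵀ with weights v′_j. Use the two resulting diagonal matrices in the definition of w.

(b) Apply Lemma 3 with v_i = ns². Then ‖PN‖_F² ≤ tr(D²P) ≤ ν′‖D‖_F². Transpose for Q. ∎

## 3. A power iteration with row and column budgets

### The sweep

With C₁ a large absolute constant, set

k = ⌈log₂(2n)⌉,  q = 4k,  Λ = ⌈C₁ log n⌉,  ρ = ⌈384Λq log n⌉,  η = 1/ρ.

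A **sweep** takes a matrix H and a budget b > 0. It starts with W₀ = 0 and with zero *load* on every row and column. A row or column is *deleted* once its load exceeds b. Let Π_t and Π′_t project onto the undeleted rows and columns after t steps, and put

H_t = Π_t(H − W_t)Π′_t,  s_t = ‖H_t‖.

A step proceeds as follows.

1. Draw Λ independent uniform sign vectors g. Let z be the longest of the vectors (H_tᵀH_t)^k g. Put y_t = z/‖z‖, c_t = ‖H_t y_t‖ and x_t = H_t y_t/c_t.
2. Add ηx_t(i)² to the load of each row i, and ηy_t(j)² to the load of each column j. Put x̄_t = Π_{t+1}x_t and ȳ_t = Π′_{t+1}y_t.
3. If x̄_tᵀH_t ȳ_t ≥ c_t/2, *accept* the step and set W_{t+1} = W_t + ηc_t x̄_t ȳ_tᵀ. Otherwise *reject* it and set W_{t+1} = W_t. The new loads are kept in both cases.

Stop after ρr acceptances or ρ rejections, or if H_t = 0 or z = 0. Return the current W.

An accepted step gives H_{t+1} = Π_{t+1}H_t(I − ηy_t y_tᵀ)Π′_{t+1}. A rejected step gives H_{t+1} = Π_{t+1}H_tΠ′_{t+1}. So s_t and ‖H_t‖_q are nonincreasing.

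### The Schatten recursion

Write G = H_tᵀH_t, G′ = H_tH_tᵀ and Φ = ‖H_t‖_q^q = tr G^{2k}. Call the step *good* if, for all i and j,

‖z‖² ≥ Φ/2,  z(j)² ≤ Λ(G^{2k})_{jj},  (H_t z)(i)² ≤ Λs_t²(G′^{2k})_{ii}.  (2)

Let 1_t indicate that the first t steps are good. Call the sweep good if all its steps are.

**Lemma 5.** A sweep is good with probability at least 1−n⁻²⁰. In a good step, c_t² ≥ s_t²/2. Moreover,

‖H_{t+1}‖_q^q 1_{t+1} ≤ (1 − 1{step t is rejected}/(128Λ)) ‖H_t‖_q^q 1_t.  (3)

A good sweep that stops before ρr acceptances ends with s_t ≤ n⁻²‖H‖.

*Proof.* Condition on the past. The variable gᵀG^{2k}g has mean Φ and variance at most 2Φ². By Paley–Zygmund, it is at least Φ/2 with probability at least 1/12.

The coordinates of G^k g and H_tG^k g are Rademacher sums. Their variances are (G^{2k})_{jj} and (G′^{2k+1})_{ii} ≤ s_t²(G′^{2k})_{ii}. By Hoeffding's inequality, (2) fails with probability at most (11/12)^Λ + 4nΛe^{−Λ/2}. A union bound over at most ρ(r+1) steps proves the first claim.

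In a good step, monotonicity of moments gives, for the chosen g,

c_t² = gᵀG^{2k+1}g / gᵀG^{2k}g ≥ (gᵀG^{2k}g/‖g‖²)^{1/(2k)} ≥ s_t²(2n)^{−1/(2k)} ≥ s_t²/2.

Together with (2), this yields

x_t(i)² ≤ 4Λ(G′^{2k})_{ii}/Φ,  y_t(j)² ≤ 2Λ(G^{2k})_{jj}/Φ.

If the step is rejected, then c_t/2 < s_t(‖x_t−x̄_t‖ + ‖y_t−ȳ_t‖). So one of ‖x_t−x̄_t‖² and ‖y_t−ȳ_t‖² is at least 1/32. Suppose it is the first; the other case is symmetric. Then the deleted rows carry at least Φ/(128Λ) of the trace of G′^{2k}. Jensen's inequality, applied in an eigenbasis of the compression of G′, gives

‖H_{t+1}‖_q^q ≤ tr(Π_{t+1}G′Π_{t+1})^{2k} ≤ tr(Π_{t+1}G′^{2k}) ≤ (1 − 1/(128Λ))Φ.

This proves (3). After ρ rejections, s_t^q ≤ n^{−3q}‖H‖_q^q ≤ n^{1−3q}‖H‖^q. The only other way for a good sweep to stop early is H_t = 0. ∎

The next lemma shows that a sweep makes progress unless H is nearly orthogonal to an approximation of each flat low-rank matrix.

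**Lemma 6.** Consider a good sweep with gain γ = ‖H‖_F² − ‖H−W‖_F². Then γ ≥ 0, and for every N,

|⟨N,W⟩| ≤ 2√(bγ) w(N).  (4)

For every ν₁-flat L of rank at most r, there is a matrix Y such that

‖L−Y‖_F² ≤ (8ν₁/b)‖L‖_F²,  (5)

⟨H,Y⟩ ≤ (16√γ + ‖H‖/n)‖L‖_F,  (6)

|⟨N,Y⟩| ≤ √ν₁ w(N)‖L‖_F for every N.  (7)

*Proof.* An accepted step decreases ‖H−W_t‖_F² by

2ηc_t x̄_tᵀH_t ȳ_t − η²c_t²‖x̄_t‖²‖ȳ_t‖² ≥ ηc_t²/2 ≥ ηs_t²/4.

Thus Γ := ηΣ_{accepted} s_t² ≤ 4γ. A coordinate of x̄_t or ȳ_t is nonzero only if its load after that step is at most b. So (1) applies to W with a_t = η, and gives (4).

*Construction of Y.* Take a compact SVD L = Σσ_j u_j v_jᵀ with σ_j nonincreasing. For integers a ≥ 0 with 2^a ≤ rank L, let L_a contain the terms with 2^a ≤ j < 2^{a+1}. Put τ_a = ‖L_a‖. Monotonicity of the σ_j gives

Σ_a 2^a τ_a² ≤ 2‖L‖_F².  (8)

Let t_a be the first time at which 2^aρ steps have been accepted, or the final time if this never happens. Define

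Y = Σ_a Π_{t_a} L_a Π′_{t_a}.

Flatness of L and (1) give (7).

*Proof of (5).* The total row load at time t_a is at most 2^a+1. So at most 2^{a+1}/b rows have been deleted by then, and the same holds for columns.

Let a(i) be the least a such that row i is deleted by time t_a, with a(i) = ∞ if there is none. Define a′(j) likewise for columns. Write L_{≥a} = Σ_{l≥a} L_l. The (i,j) entry of L−Y equals that of L_{≥min(a(i),a′(j))}. Every row and column of L_{≥a} has squared norm at most ν₁τ_a². With τ_∞ = 0,

‖L−Y‖_F² ≤ ν₁Σ_i τ_{a(i)}² + ν₁Σ_j τ_{a′(j)}² ≤ 2ν₁Σ_a (2^{a+1}/b)τ_a².

Now apply (8).

*Proof of (6).* Let s(u) equal the value of s_t at the l-th accepted step when (l−1)η < u ≤ lη. Set s(u) = 0 beyond the last acceptance. Then s is nonincreasing and ∫s² = Γ. Put I_a = ∫₀^{2^a} s.

Cauchy–Schwarz gives I_a² ≤ 2·2^{a/2} ∫₀^{2^a} s(u)²√u du. Summing a geometric series,

Σ_a 2^{−a}I_a² ≤ 2(1−2^{−1/2})⁻¹Γ ≤ 7Γ.  (9)

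Since Π_tHΠ′_t = H_t + Π_tW_tΠ′_t and ‖W_{t_a}‖_* ≤ I_a,

⟨H,Y⟩ ≤ Σ_a (s_{t_a}‖L_a‖_* + I_aτ_a).

If 2^aρ steps were accepted, then s_{t_a} ≤ 2^{−a}I_a, and we use ‖L_a‖_* ≤ 2^aτ_a. Otherwise s_{t_a} ≤ n⁻²‖H‖ by Lemma 5. By (8) and (9),

⟨H,Y⟩ ≤ 2Σ_a I_aτ_a + n⁻²‖H‖‖L‖_* ≤ (8√Γ + ‖H‖/n)‖L‖_F.

Since Γ ≤ 4γ, this is (6). ∎

### The denoiser

Fix a constant integer J ≤ n and a number ν₁ ≥ 1/n. Put b = Jν₁. Given a matrix R, start from Z = 0 and repeat the following J times.

1. Replace Z by θZ, where θ ∈ [0,1] minimizes ‖R−θZ‖_F.
2. Record Z, run a sweep on R−Z with budget b, and add its output to Z.

Return the recorded Z whose sweep had the smallest gain.

All iterates have rank at most Jρr, and each step uses O(kΛ) matrix–vector products. If R has m₀ nonzero entries, the total cost is Õ((m₀+nr)r). This includes the inner products needed for θ and for the gains.

**Proposition 7.** Suppose all J sweeps are good. For every decomposition R = E+N and every ν₁-flat L of rank at most r, the output satisfies

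‖Z−E‖_F² ≲ ‖E−L‖_F² + J^{−1/2}(‖E‖_F+‖L‖_F)² + J³ν₁w(N)².

The implied constant does not depend on J.

*Proof.* Put S = ‖E‖_F+‖L‖_F and ξ = √b w(N). The quantity ‖R‖_F² − ‖R−Z‖_F² starts at zero and never decreases. Let f be its final value, so that the gains satisfy Σγ_j ≤ f.

Every iterate is a combination of sweep outputs with coefficients in [0,1]. By (4), every iterate satisfies |⟨N,Z⟩| ≤ 2ξ√(Jf). For the final iterate,

f = ‖E‖_F² − ‖E−Z‖_F² + 2⟨N,Z⟩ ≤ S² + 4ξ√(Jf).

Hence √f ≤ S + 4√J ξ.

Now let Z be the output and e = ‖E−Z‖_F. Its sweep has gain at most f/J, and the choice of θ ensures ⟨R−Z,Z⟩ ≥ 0. Take Y from Lemma 6 for this sweep. We have the identity

e² = ⟨E−Z,E−Y⟩ + ⟨R−Z,Y⟩ − ⟨R−Z,Z⟩ − ⟨N,Y⟩ + ⟨N,Z⟩.

Apply (5)–(7), using ‖R−Z‖/n ≤ (e+w(N))/n ≤ e/n + ξ. This gives

e² ≤ e(‖E−L‖_F + √(8/J) S) + S(16√(f/J) + e/n + 2ξ) + 2ξ√(Jf).

Insert the bound on √f and absorb the terms linear in e. We obtain

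e² ≲ ‖E−L‖_F² + S²/√J + √J ξS + Jξ².

Finally, √J ξS ≤ S²/√J + J^{3/2}ξ² and ξ² = Jν₁w(N)². ∎

## 4. Halving the error at sampling rate O(ν)

The error M−X of an estimate X need not be flat. We split it into a part that can be estimated linearly and a part that is nearly flat. Let P_M and Q_M project onto the column and row spaces of M.

**Lemma 8.** Let X have rank at most r, and put δ = ‖X−M‖_F. From X and ν alone, in O(nr²) operations, one can compute projectors P and Q onto 16ν-flat subspaces of dimension at most r such that

‖(I−P)M‖_F ≤ 7δ,  ‖M(I−Q)‖_F ≤ 7δ.

Put E₀ = (I−P)M(I−Q). For each J ≥ 1 there is a 25Jν-flat matrix L of rank at most r with

‖L‖_F ≤ 7δ,  ‖E₀−L‖_F ≤ 14δ/√J.

*Proof.* Take a compact SVD X = UΣVᵀ with nonincreasing singular values σ_l. In each row of U, keep the longest initial segment of squared norm at most 4ν and set the rest to zero. Call the result Ũ.

Let u be a row of U and z the corresponding row of P_MU, so ‖z‖² ≤ ν. Put h = Σ_l σ_l²(u_l−z_l)². If j is the first discarded index, then h ≥ σ_j²(2√ν−√ν)² = σ_j²ν. Therefore

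Σ_{l≥j} σ_l²u_l² ≤ 2h + 2σ_j²ν ≤ 4h.

Summed over all rows, the quantities h equal ‖(I−P_M)X‖_F² ≤ δ². So K = ŨUᵀ satisfies ‖(I−K)X‖_F ≤ 2δ, and its rows have norm at most 2√ν.

Let 𝒮 be the span of the right singular vectors of I−K with singular values at most 1/2. For x ∈ 𝒮 we have ‖Kx‖ ≥ ‖x‖/2, so |(Kx)(i)| ≤ 4√ν‖Kx‖. Thus K𝒮 is 16ν-flat and has dimension at most r. Let P project onto it. By the SVD of I−K,

‖(I−P)X‖_F ≤ ‖X−KP_𝒮X‖_F ≤ ‖(I−P_𝒮)X‖_F + ‖(I−K)P_𝒮X‖_F ≤ 4δ + 2δ.

Hence ‖(I−P)M‖_F ≤ 7δ. The computation takes place in the span of the columns of U and Ũ, which has dimension at most 2r. Construct Q from Xᵀ in the same way.

For the last claim, B = (I−P)P_M has rows of norm at most 5√ν, and E₀ = BM(I−Q). Let P′ project onto the left singular vectors of B with singular values at least J^{−1/2}. Then P′ ⪯ JBBᵀ, so its range is 25Jν-flat. Also ‖(I−P′)E₀‖_F ≤ 7δ/√J. Define Q′ symmetrically and take L = P′E₀Q′. ∎

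### One stage

Let 𝒫_Ω keep the entries in Ω and set the others to zero. A stage takes X of rank at most r and two fresh independent Bernoulli(p₀) sets Ω₁ and Ω₂. Put S_i = p₀⁻¹𝒫_{Ω_i}.

1. Compute P and Q by Lemma 8. Let 𝒯B = B − (I−P)B(I−Q).
2. Set X′ = 𝒯(X + S₁(A−X)).
3. Run the denoiser on R = S₂(A−X′) with ν₁ = 25Jν, obtaining Z.
4. Return a best rank-r approximation X⁺ of X′+Z.

The cost is Õ((|Ω₁|+|Ω₂|+nr)r).

**Proposition 9.** There are absolute constants J and C₀ with the following property. Let p₀ ≥ C₀ν. Let 𝒢 be an event, and suppose (X, 1_𝒢, Ξ) is independent of (Ω₁, Ω₂). Let 𝒢⁺ be the event that 𝒢 holds and all sweeps of this stage are good. Then

𝔼[‖X⁺−M‖_F² 1_{𝒢⁺}] ≤ ¼𝔼[‖X−M‖_F² 1_𝒢] + C‖Δ‖_F² + Cνn²σ²/p₀.  (10)

*Proof.* Write 𝔼′[·] = 𝔼[· 1_𝒢] and set

d² = 𝔼′‖X−M‖_F²,  u = ν/p₀ ≤ 1,  V = d² + ‖Δ‖_F² + n²σ².

Put M′ = M+Δ and E = M′−X′. Define

N₁ = (S₁−I)(M′−X) + S₁Ξ,  N₂ = (S₂−I)E + S₂Ξ.

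Then X′ = 𝒯(M′+N₁), R = E+N₂, and

E = E₀ + (I−P)Δ(I−Q) − 𝒯N₁.

Conditionally on X and 1_𝒢, the first term of N₁ has independent centered entries of total variance at most ‖M′−X‖_F²/p₀. Also ‖𝒯(e_i e_jᵀ)‖_F² ≤ 32ν for all i and j.

Unconditionally, S₁Ξ has independent centered entries of variance at most σ²/p₀. Corollary 4(b) is uniform in P and Q, so it applies even though they may depend on Ξ. Since ‖𝒯B‖_F² ≤ ‖PB‖_F² + ‖BQ‖_F², these two estimates give 𝔼′‖𝒯N₁‖_F² ≲ uV.

With L from Lemma 8, it follows that

𝔼′‖E−L‖_F² ≲ d²/J + ‖Δ‖_F² + uV,

𝔼′(‖E‖_F+‖L‖_F)² ≲ d² + ‖Δ‖_F² + uV.

Apply Corollary 4(a) to (S₂−I)E conditionally on E and 1_𝒢, and to S₂Ξ unconditionally. This gives

ν𝔼′w(N₂)² ≲ u(𝔼′‖E‖_F² + n²σ²) ≲ uV.

Since rank M ≤ r,

‖X⁺−M‖_F ≤ 2‖X′+Z−M‖_F ≤ 2‖Z−E‖_F + 2‖Δ‖_F.

Proposition 7 now bounds the left side of (10) by C₂(d²/√J + ‖Δ‖_F² + J⁴uV), with C₂ independent of J. Choose J so that C₂/√J ≤ 1/8. Then choose C₀ ≥ 1 so that C₂J⁴/C₀ ≤ 1/8. ∎

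### Proof of Theorem 2

From Ω we can simulate independent Bernoulli sets whose rates sum to at most p. To do so, thin Ω to the rate of their union, and give each retained position an independent membership pattern conditioned to be nonempty. Successive memberships can be drawn by binary search in a table of cumulative probabilities. By a Chernoff bound, |Ω| and the total size of the sets are O(m), except with probability e^{−cn}.

Start from X = 0 and run T = ⌊p/(4C₀ν)⌋ stages with rates

p_t = C₀ν + 2^{t−T}p/8,  t = 1, …, T.

Then 2Σp_t ≤ p. Let 𝒢 be the event that the size bounds hold and all sweeps are good. Since T ≤ n, it has probability at least 1−n⁻³. Iterating (10) gives

𝔼[‖X̂−M‖_F² 1_𝒢] ≤ 4^{−T}‖M‖_F² + CΣ_t 4^{t−T}(‖Δ‖_F² + νn²σ²/p_t).

The sum is O(‖Δ‖_F² + νn²σ²/p). Finally Tnr ≤ m, so the total cost is Õ(mr). ∎

## 5. Reusing the sample: proof of Theorem 1

Now Δ = Ξ = 0. At scale λ ∈ 2^ℤ we maintain the invariant

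rank X ≤ r,  ‖X−M‖_F ≤ λ.  (11)

Each round halves λ. We describe two ways to do this. The global step fails with small probability at any given scale. The local step succeeds at all but O(r log n) scales, and a test prevents it from returning a wrong answer.

### The global step

Put T = ⌈19 log₂ n⌉. Once and for all, extract from Ω a family of 2T independent batches of rate C₀ν. This is possible because p ≥ Cν log n. Let 𝒟 denote Ω together with these batches.

Let Pass(X) be the result of T stages started from X, using these batches and fresh internal randomness. Suppose X is independent of 𝒟 and ‖X−M‖_F ≤ n¹⁵λ. Since 4^{−T} ≤ n⁻³⁸, inequality (10) and Markov's inequality give

ℙ(‖Pass(X)−M‖_F > λ/2) ≤ 4n⁻⁸ + TJn⁻²⁰ ≤ n⁻⁶.  (12)

Our iterate does depend on 𝒟, so we first mask that dependence. Put τ = n⁷λ. Draw independent standard Gaussian matrices G, G′, G″ of sizes n₂×r, n₁×r and r×n₂. Let F be the Gram–Schmidt basis of the columns of XG+τG′, and define

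Refresh_λ(X) = F(FᵀX + τG″).

The global step returns Pass(Refresh_λ(X)).

**Lemma 10.** For any fixed X satisfying (11), the laws of Refresh_λ(X) and Refresh_λ(M) are within n⁻⁶ in total variation. Moreover, ‖Refresh_λ(M)−M‖_F ≤ n¹⁵λ with probability at least 1−2n⁻⁶.

*Proof.* Compare the laws of (G, XG+τG′, FᵀX+τG″) for the inputs X and M. By the chain rule, their relative entropy is

(𝔼‖(X−M)G‖_F² + 𝔼‖Fᵀ(X−M)‖_F²)/(2τ²) ≤ (r+1)λ²/(2τ²).

The output is the same function of this triple in both cases. Pinsker's inequality proves the first claim.

For the second, take a compact SVD M = UΣVᵀ of rank r′. Let G₁ and G′₁ be the first r′ columns of G and G′. For input M,

M = MG₁(VᵀG₁)⁻¹Vᵀ,  (I−FFᵀ)MG₁ = −τ(I−FFᵀ)G′₁.

Hence

‖Refresh_λ(M)−M‖_F ≤ τ‖G′‖_F‖(VᵀG₁)⁻¹‖ + τ‖G″‖_F.

A standard Gaussian d×d matrix B satisfies ℙ(‖B⁻¹‖_F ≥ 6√d/δ) ≤ δ [19, Lemma i.A.3]. Apply this with δ = n⁻⁶. By Gaussian concentration, ‖G′‖_F and ‖G″‖_F are both at most 2n, except with probability n⁻⁶. The error is then at most n⁸τ. ∎

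Define

φ_λ(𝒟) = ℙ(‖Pass(Refresh_λ(M))−M‖_F > λ/2 | 𝒟).

For fixed λ, the matrix Refresh_λ(M) is independent of 𝒟. So (12) and Lemma 10 give 𝔼φ_λ ≤ 3n⁻⁶. Now condition on 𝒟 and on any history for which (11) holds. By the total variation bound, the global step fails to halve the error bound with conditional probability at most

φ_λ(𝒟) + n⁻⁶.  (13)

### The local step

Write ‖B‖_Ω = p^{−1/2}‖𝒫_ΩB‖_F, which is at most √n‖B‖_F. Put B^⊥ = (I−P_M)B(I−Q_M).

On the space {B : B^⊥ = 0}, the quadratic form ‖B‖_Ω² is a sum of independent positive semidefinite forms. Each has norm at most 2ν/p, and their sum has expectation ‖B‖_F². The matrix Chernoff inequality [20] shows that, except with probability 2n²e^{−cp/ν} ≤ n⁻⁴, we have 0.9‖B‖_F ≤ ‖B‖_Ω ≤ 1.1‖B‖_F throughout this space. Call this event ℛ. On ℛ, every matrix B satisfies

|‖B‖_Ω − ‖B‖_F| ≤ 0.1‖B‖_F + 2√n‖B^⊥‖_F.  (14)

Given X and λ, let X° keep the terms of the SVD of X with singular values at least n²λ. Let P and Q now project onto the column and row spaces of X°, and let 𝒯B = B − (I−P)B(I−Q). Starting from Z = X°, perform eight updates

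Z ← Z + p⁻¹𝒯𝒫_Ω(M−Z).

The local step *passes* if ‖Z−X‖_F ≤ 2λ and ‖Z−M‖_Ω ≤ λ/8. Both quantities are computable from the data. If it passes, it returns a best rank-r approximation of Z. The cost is O(|Ω|r + nr²).

Call λ **critical** if M has a singular value in [n⁻²λ, 2n²λ]. The critical elements of 2^ℤ form a deterministic set of size at most r(4 log₂ n + 2) ≤ n².

**Lemma 11.** Assume ℛ and (11). If the local step passes, its output is within λ/2 of M in Frobenius norm. If λ is not critical, it passes.

*Proof.* We have (I−P_M)P = (I−P_M)(X−M)(X°)†, so ‖(I−P_M)P‖ ≤ n⁻². Likewise ‖Q(I−Q_M)‖ ≤ n⁻². Every B in the range of 𝒯 equals PB + (I−P)BQ, and X° = XQ. Therefore

‖B^⊥‖_F ≤ 2n⁻²‖B‖_F for B ∈ range 𝒯, and ‖(X°)^⊥‖_F ≤ n⁻²λ.  (15)

Suppose the step passes. Then Z−X° = 𝒯(Z−X) has Frobenius norm at most 2λ. By (15), ‖(Z−M)^⊥‖_F ≤ 5n⁻²λ. By (14),

0.9‖Z−M‖_F ≤ λ/8 + 10n^{−3/2}λ.

So ‖Z−M‖_F ≤ λ/4. Truncation to rank r at most doubles this error.

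Suppose now that λ is not critical. Split the SVD of M as M₁+M₂, where M₁ contains the singular values above 2n²λ. Then ‖M₂‖_F ≤ n^{−3/2}λ. By Weyl's inequality, rank X° = rank M₁. Hence ‖X−X°‖_F ≤ ‖X−M₁‖_F ≤ 2λ, and ‖X°−M₁‖_F ≤ 4λ. Writing M₁ = M₁M₁†M₁ gives

‖(I−P)M₁(I−Q)‖_F ≤ (4λ)²/(2n²λ) = 8λ/n².

It follows that ‖M−𝒯M‖_F ≤ 9n^{−3/2}λ and ‖M−𝒯M‖_Ω ≤ 9λ/n.

By (14) and (15), 0.8‖B‖_F ≤ ‖B‖_Ω ≤ 1.2‖B‖_F on the range of 𝒯. So ‖Z−M‖_Ω has a unique minimizer Z* there, and each update at least halves the Frobenius distance to Z*.

The matrix Z*−𝒯M is the projection of M−𝒯M onto this range in the seminorm ‖·‖_Ω. Thus ‖Z*−M‖_Ω ≤ 9λ/n and ‖Z*−M‖_F ≤ 21λ/n. In particular ‖X°−Z*‖_F ≤ 4λ. After eight updates, ‖Z−Z*‖_F ≤ λ/64, and both tests pass. ∎

### Conclusion of the proof

Start from X₀ = 0. Let λ₀ be the least power of two that is at least 2‖M‖_Ω. On ℛ we have ‖M‖_F ≤ λ₀ ≤ 5‖M‖_F, so (11) holds initially.

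In round j, use the scale λ = 2^{−j}λ₀. Try the local step, and use the global step if the local step does not pass. Each round costs Õ(mr) on the event that Ω and the batches have total size O(m).

On ℛ, Lemma 11 shows that the first failure of (11) can arise only from a global step at a critical scale. Each scale is visited at most once. By (13), the probability of any failure in the whole infinite run is at most

ℙ(ℛᶜ) + e^{−cn} + Σ_{λ critical}(𝔼φ_λ + n⁻⁶) ≤ 5n⁻⁴ + e^{−cn} ≤ n⁻³.

Outside this event, ‖X_j−M‖_F ≤ 2^{−j}λ₀ ≤ 5·2^{−j}‖M‖_F for every j. ∎

## References

1. J.-F. Cai, X. Lu, J. You. Near-optimal nonconvex matrix completion. arXiv:2609.17048, 2026.
2. E. Candès, T. Tao. The power of convex relaxation: near-optimal matrix completion. *IEEE Trans. Inf. Theory*, 2010.
3. Y. Chen. Incoherence-optimal matrix completion. *IEEE Trans. Inf. Theory*, 2015.
4. L. Ding, Y. Chen. Leave-one-out approach for matrix completion: primal and dual analysis. *IEEE Trans. Inf. Theory*, 2020.
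5. D. Gamarnik, Q. Li, H. Zhang. Matrix completion from O(n) samples in linear time. COLT 2017.
6. E. Hariri. Optimal matrix completion. arXiv:2611.40571, 2026.
7. D. Huang, J. Niles-Weed, R. Ward. Streaming k-PCA: efficient guarantees for Oja's algorithm, beyond rank-one updates. COLT 2021.
8. P. Jain, P. Netrapalli. Fast exact matrix completion with finite samples. COLT 2015.
9. J. Kelner, J. Li, A. Liu, A. Sidford, K. Tian. Matrix completion in almost-verification time. FOCS 2023.
10. R. Keshavan, A. Montanari, S. Oh. Matrix completion from a few entries. *IEEE Trans. Inf. Theory*, 2010.
11. V. Koltchinskii, K. Lounici, A. Tsybakov. Nuclear-norm penalization and optimal rates for noisy low-rank matrix completion. *Ann. Statist.*, 2011.
12. H. Yan, Y. Cao, Y. Tong, Q. Zhang, C. Lu, X. Hu, B. Zhou. Achieving order-optimal matrix completion via nuclear norm minimization. arXiv:2612.05894, 2026.
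13. Y. Chen, Y. Chi, J. Fan, C. Ma, Y. Yan. Noisy matrix completion: understanding statistical guarantees for convex relaxation via nonconvex optimization. *SIAM J. Optim.*, 2020.
14. Y. Dong, S. Hopkins, J. Li. Quantum entropy scoring for fast robust mean estimation and improved outlier detection. NeurIPS 2019. Also I. Diakonikolas, D. Kane, A. Pensia, T. Pittas, Streaming algorithms for high-dimensional robust statistics, ICML 2022.
15. J. Batson, D. Spielman, N. Srivastava. Twice-Ramanujan sparsifiers. *SIAM J. Comput.*, 2012. Also N. Srivastava, R. Vershynin, Covariance estimation for distributions with 2+ε moments, *Ann. Probab.*, 2013.
16. E. Rebrova, R. Vershynin. Norms of random matrices: local and global problems. *Adv. Math.*, 2018. Also A. Gittens, J. Tropp, Error bounds for random matrix approximation schemes, 2009.
17. N. Halko, P.-G. Martinsson, J. Tropp. Finding structure with randomness. *SIAM Review*, 2011.
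18. C. Dwork, V. Feldman, M. Hardt, T. Pitassi, O. Reingold, A. Roth. Preserving statistical validity in adaptive data analysis. STOC 2015.
19. Z. Allen-Zhu, Y. Li. First efficient convergence for streaming k-PCA: a global, gap-free, and near-optimal rate. FOCS 2017.
20. J. Tropp. User-friendly tail bounds for sums of random matrices. *Found. Comput. Math.*, 2012.
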